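\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}

\def\F{\mathbb{F}}
\def\Ex{\mathbb{E}}
\def\eps{\varepsilon}
\def\dist{\mathrm{dist}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}

\title{Correlation Testing at Constant Rate in the High Error Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $U^2$ norm detects, with four queries, whether a function has noticeable correlation with the Hadamard code. Hatami and Lovett proved that over fields that are not too small, Gowers norms account for all correlation tests of sparse affine invariant properties. The corresponding codes have polylogarithmic dimension.

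We show that correlation testing itself does not force such a low rate. For every $\eps>0$ we construct binary linear codes of constant rate and relative distance at least $1/2-\eps$, together with a six-query test whose bias lies between two fixed powers of the correlation of the input with the code, up to constant factors and an additive $\eps$. Neither the number of queries nor the powers depend on $\eps$. It follows that there are correlation testable codes of distance $1/2-o(1)$ whose rate tends to zero arbitrarily slowly, which is best possible. The same codes have a four-query test with the soundness of the Blum--Luby--Rubinfeld test up to an additive $\eps$, and a three-query test which is sound down to acceptance probability $1/2+O(\eps)$.

The proof places a left-right Cayley code and a low soundness direct product tester on the same group. Another ingredient is a hierarchy of Hadamard encodings in which every level is verified by the levels above it.
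\end{abstract}

\noindent{\sc Keywords:} property testing, locally testable codes, high-dimensional expanders.

\tableofcontents

\section{Introduction}

The linearity test of Blum, Luby, and Rubinfeld~\cite{BLR} has two remarkable features. It reads only three bits, and it remains informative in the high error regime: a function that passes it slightly more often than a random function must be correlated with a linear function~\cite{BCHKS}. The second feature is the starting point of optimal inapproximability results such as those of H{\aa}stad~\cite{Has}. Its price is length. The Hadamard code spends $2^n$ bits on a message of $n$ bits.

In the low error regime this price is now known to be unnecessary. Dinur, Evra, Livne, Lubotzky, and Mozes~\cite{DELLM}, and independently Panteleev and Kalachev~\cite{PK}, constructed locally testable codes with constant rate, distance and query complexity. However, their analysis gives information only about words that pass the test with probability close to one.

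In the high error regime, Hatami and Lovett~\cite{HL} asked which properties admit a fixed test that detects correlation. They answered this for affine invariant properties: if the field is not too small, then one finds only correlation with polynomials of bounded degree. In this article we answer the quantitative question for codes without any symmetry assumption. Roughly speaking, correlation testing places no restriction on the rate of a code beyond the one already imposed by its distance.

\subsection{Notations}
Logarithms are in base two. A code is a linear subspace $D\subseteq\F_2^N$, its rate is $\dim(D)/N$, and $\dist$ denotes relative Hamming distance. Received words are written as functions $f:[N]\to\{-1,1\}$. The \emph{correlation} of $f$ with $D$ is
$$\|f\|_{u(D)}:=\max_{c\in D}\left|\Ex_{X\in[N]}\big[f(X)(-1)^{c(X)}\big]\right|.$$
We call $D$ \emph{$\eps$-balanced} if $|\Ex[(-1)^{c(X)}]|\le\eps$ for every nonzero $c\in D$. Such a code has distance at least $(1-\eps)/2$.

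A \emph{parity test} $T$ with $q$ queries is a distribution over $(X_1,\ldots,X_q)\in[N]^q$ such that $\sum_i c(X_i)=0$ for all $c\in D$. It accepts $f$ if $\prod_i f(X_i)=1$. Its \emph{bias} on $f$ is $T(f):=\Ex[\prod_i f(X_i)]$, so that the acceptance probability is $(1+T(f))/2$.

\subsection{Correlation testable properties}
Let $D$ be the Hadamard code and let $\gamma=\|f\|_{u(D)}$. The linearity test has bias $\sum_\alpha\widehat f(\alpha)^3\le\gamma$. This is an inverse theorem: bias implies correlation. The $U^2$ test has bias $\sum_\alpha\widehat f(\alpha)^4$, which lies between $\gamma^4$ and $\gamma^2$. It thus also satisfies a direct theorem: correlation implies bias, no matter how the errors are placed. The following definition asks for both.

\begin{definition}[Correlation testable properties~\cite{HL}]\label{def:ct}
Let $D_n$ be a set of functions $\F_2^n\to\F_2$. The family $(D_n)$ is correlation testable with $q$ queries if there are a predicate on $q$ bits, and for each $n$ a distribution of $q$ query points, with the following property. For every $\gamma>0$ there are $\delta\in(0,\gamma)$ and $\theta^-<\theta^+$ such that, for large $n$, the predicate holds with probability at least $\theta^+$ when $\|f\|_{u(D_n)}\ge\gamma$, and at most $\theta^-$ when $\|f\|_{u(D_n)}\le\delta$.
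\end{definition}

The number of queries is not allowed to depend on $\gamma$. Without a distance requirement there are uninteresting examples of large dimension, such as direct sums of short first order Reed--Muller codes. In an $o(1)$-balanced code, on the other hand, a word has noticeable correlation with only a bounded number of codewords, so the test has to detect a global structure. Our main result is the following.

\begin{theorem}[Main theorem]\label{thm:main}
For every $\eps>0$ there exists $R>0$ such that for every sufficiently large $N$ there is an $\eps$-balanced code $D\subseteq\F_2^N$ of rate at least $R$, with parity tests $T_6,T_4,T_3$ that make six, four and three queries respectively, for which the following holds. For every $f:[N]\to\{-1,1\}$, with $\gamma:=\|f\|_{u(D)}$,
\begin{enumerate}
\item[(i)] $\gamma^6/9-\eps\;\le\; T_6(f)\;\le\; 6\gamma^2\log^2(4/\gamma)+\eps$;
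\item[(ii)] $|T_4(f)|\le\gamma+\eps$;
\item[(iii)] $|T_3(f)|\le\gamma\log(4/\gamma)+\eps$.
\end{enumerate}
For fixed $\eps$, the code and the tests can be constructed in time polynomial in $N$.
\end{theorem}

Part (i) is an analog of the direct and inverse theorems for the $U^2$ norm, on linearly many points rather than exponentially many. It has the following consequence.

\begin{corollary}\label{cor:ct}
Let $R(n)$ be any sequence tending to zero. There is a family of $o(1)$-balanced codes $D_n$ of length $2^n$, of rate at least $R(n)$ for large $n$, which is correlation testable with six queries.
\end{corollary}

By the Plotkin bound the rate of an $o(1)$-balanced code must tend to zero, so Corollary~\ref{cor:ct} is best possible.

Parts (ii) and (iii) concern local testing in the usual sense. Let $D'$ be the span of $D$ and the all-ones word. The test $T_4$ accepts every word of $D'$, and (ii) implies
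$$\Pr[T_4\text{ rejects }f]\ge\dist(f,D')-\eps/2\qquad\text{for every }f.$$
Up to the additive error, this is the guarantee that~\cite{BCHKS} proved for the Hadamard code. Part (iii) shows that three queries suffice to reach the threshold $1/2$, the acceptance probability of a random word.

\paragraph{Earlier work}
Kopparty and Saraf~\cite{KS} proved that sparse unbiased linear codes are testable in the high error regime. These codes have logarithmic dimension. Low soundness is known at nearly linear length for PCPs, through the work of Moshkovitz and Raz~\cite{MR} and of Bafna, Minzer, and Vyas~\cite{BMV}. These constructions lose a super-constant factor in length, and they do not address the direct theorem. Gap amplification~\cite{Din} loses only a constant factor, but it does not reach small soundness~\cite{Bog}.

Direct product testers of linear size and small soundness were constructed by Bafna, Lifshitz, and Minzer~\cite{BLM} and by Dikstein, Dinur, and Lubotzky~\cite{DDL}, building on~\cite{BM,DD24}. O'Donnell and Singer~\cite{OS} obtained such testers from coset complexes. A direct product tester certifies approximate agreement with \emph{some} global function, and does not by itself yield a code of large distance. Our proof uses the results of~\cite{OS} and~\cite{DELLM}, and the spectral expansion of coset complexes, as black boxes. They are stated in Section~\ref{sec:coset}.

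\paragraph{Paper organization}
Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:coset} introduces the complexes and the base code. Section~\ref{sec:repair} shows how to repair a system of local views, and Section~\ref{sec:global} proves the local-to-global theorem. Theorem~\ref{thm:main} and Corollary~\ref{cor:ct} are proved in Section~\ref{sec:main}. Section~\ref{sec:conclusion} lists some open problems.

\section{Proof overview}\label{sec:overview}

We begin with a locally testable code $C$ whose coordinates are the elements of a group $G$. We cover $G$ by blocks of bounded size, and write down the Hadamard encoding of the restriction of a codeword to each block. This costs only a constant factor in the rate. As in~\cite{Has}, Fourier analysis turns a word that passes a parity test into short lists of assignments to the blocks, with a small amount of agreement between them. There are three difficulties.

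\subsection{Constraints that do not fit in the tester}
A direct product tester turns small agreement into a global function. To conclude that this function is a codeword, the constraints of $C$ must be visible inside the faces of the tester. In~\cite{BMV} a similar problem is solved by routing, at a polylogarithmic cost.

We use symmetry instead. The tester is a coset complex of $G$, so its edges come from multiplication on the right. The constraints of $C$ involve multiplication on both sides. We let each vertex also report the values on its left translates, and we compare a block with randomly translated sub-blocks. A single global function is then consistent with a small fraction of the translations. The translations form a grid built from generators of large prime order, and a dense subset of this grid forces consistency with every generator.

\subsection{Errors that are too large}
The tester leaves a small constant fraction of errors. This is far more than the test of $C$ can tolerate, since the constants of $C$ depend on the degree of the complex. We therefore let every vertex report a very large neighborhood. One round of plurality voting halves the number of inconsistent edges and shrinks the neighborhoods by one step. After many rounds the error is as small as we wish, and the resulting codeword explains the inner part of a typical neighborhood exactly.

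\subsection{The direct theorem}
The outer part of a block is verified only by larger blocks. Moreover, the direct theorem forbids us to rely on a small auxiliary part of the word, as the errors may destroy it. We thus use many levels of blocks, all of the same weight, and let each level be verified by the levels above it. Such a test detects correlation with a codeword on an \emph{initial segment} of the levels. To convert this into correlation on all levels, we number the levels by $\F_2^\ell$ and add to the code the linear functions of the level. The test $T_6$ spends four queries on the $U^2$ norm across levels, and two on a block that contains them.

\section{Coset complexes}\label{sec:coset}

We use the complexes of Kaufman and Oppenheim~\cite{KO}, in the version of~\cite{KOW,OS}. Fix an integer $d\ge2$ and a prime $p$. For $\nu>3d$, represent $\F_{p^\nu}$ as a quotient of $\F_p[X]$, and let $G:=\mathrm{SL}_{d+1}(\F_{p^\nu})$, with rows and columns indexed modulo $d+1$. Let $s_1,\ldots,s_m$, where $m=4(d+1)$, be the elementary matrices $e_{j,j+1}(X^a)$ with $0\le a\le3$. For $0\le i\le d$, let $H_i$ be generated by those with $j+1\ne i$.

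Every $s_l$ has order $p$ and lies in all but at most one of the $H_i$. The order of $H_i$ does not depend on $\nu$. We call a quantity \emph{bounded} if it has an upper bound independent of $\nu$. Define the balls
$$B_r:=(H_0\cup\ldots\cup H_d)^r\subseteq G.$$
They are symmetric and nested, and each has bounded size.

A \emph{vertex} of type $i$ is a coset $gH_i$. A \emph{face} of type $I\subseteq\{0,\ldots,d\}$ is a set $\{gH_i:i\in I\}$, and an \emph{edge} is a face of size two. A random face of size $k$ is obtained by choosing $g\in G$ and a set $I$ of size $k$ uniformly. Fractions of vertices, edges and faces always refer to this distribution. Left multiplication by $G$ preserves it.

\subsection{Expansion and agreement}
Let $P_I$ be the conditional expectation on $L^2(G)$ given the face of type $I$. In particular $P_\emptyset=\Ex$. The complexes are local spectral expanders~\cite{KO,KOW,OS}, and the bound of Dikstein and Dinur on colored walks~\cite{DD19}, applied in links, gives the following.

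\begin{theorem}[Expansion]\label{thm:exp}
For every $d$ and $\lambda>0$, if $p$ is sufficiently large, then for all $\nu>3d$ and all sets of types $I,I'$ we have $\|P_IP_{I'}-P_{I\cap I'}\|\le\lambda$.
\end{theorem}

We always assume $\lambda\le\min(1/200,1/(d+1),\lambda_0)$, where $\lambda_0$ is the absolute constant of Theorem~\ref{thm:dellm} below.

Suppose that every face $\rho$ of size $k$ is given a tuple $y_\rho\in\Delta^\rho$, where $\Delta$ is a finite alphabet. The \emph{V-test} chooses $g\in G$ and two sets of $k$ types that meet in exactly $\sqrt k$ types, uniformly at random. It accepts if the tuples of the two resulting faces agree on their common vertices.

\begin{theorem}[Direct product testing~\cite{OS}]\label{thm:os}
For all $\delta,\theta>0$ there exists $\pi>0$ such that the following holds for every sufficiently large square $k$, every $d$ sufficiently large in terms of $k$, every prime $p$ sufficiently large in terms of $d$, every $\nu>3d$, and every finite $\Delta$. If the V-test accepts with probability at least $\delta$, then there is a function $S$ from the vertices to $\Delta$ with
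$$\Pr_\rho[\dist(y_\rho,S|_\rho)\le\theta]\ge\pi.$$
\end{theorem}

In~\cite{OS} this is stated with $\theta=\exp(-\delta^{-\Omega(1)})$ and $\pi=\delta^{O(1)}$. The form above follows by decreasing $\delta$. We also need two standard consequences of expansion.

\begin{lemma}[Sampling]\label{lem:sample}
Let $\varphi$ be a $[-1,1]$-valued function on the faces of size $a$, with mean $\mu$. For a random face $\sigma$ of size $k\ge a$,
$$\Ex_\sigma\big(\Ex_{\tau\subseteq\sigma}[\varphi(\tau)]-\mu\big)^2\le 9a^2/k.$$
\end{lemma}
\begin{proof}
Let $\varphi_I\in L^2(G)$ be the restriction of $\varphi$ to the faces of type $I$, and let $\mu_I$ be its mean. The left-hand side is the average of $\langle\varphi_I-\mu,\varphi_{I'}-\mu\rangle$ over independent $a$-subsets $I,I'$ of a random $k$-set of types. Intersecting pairs contribute at most $4a^2/k$. For a disjoint pair, the inner product is at most $(\mu_I-\mu)(\mu_{I'}-\mu)+\lambda$.

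The product $(\mu_I-\mu)(\mu_{I'}-\mu)$ has mean zero over independent $a$-subsets of $\{0,\ldots,d\}$. Under that distribution the disjoint pairs therefore contribute at most $4a^2/(d+1)$. Under our distribution they are still uniform and are no more likely, so the same upper bound holds. The total is at most $8a^2/k+\lambda$.
\end{proof}

\begin{lemma}[Covering]\label{lem:cover}
If $U\subseteq G$ has density $\mu>0$ and $r$ is even, then $UB_r$ has density at least $1-2^{-r}/\mu$.
\end{lemma}
\begin{proof}
The function $(P_{\{0\}}P_{\{1\}})^{r/2}1_U$ has mean $\mu$ and variance at most $\lambda^r\mu$, and it vanishes outside $UB_r$. Apply Chebyshev's inequality.
\end{proof}

\subsection{The base code}
Let $A,A'$ be symmetric subsets of a finite group $\Gamma$ that do not contain the identity, such that $ag\ne gb$ for all $a\in A$, $b\in A'$, $g\in\Gamma$. The \emph{squares} are the four-cycles $(g,gb,agb,ag)$. Each has four distinct corners, and can be rooted at any of them. The squares rooted at $g$ are indexed by $A\times A'$.

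\begin{theorem}[{\cite[Sections 4 and 5]{DELLM}}]\label{thm:dellm}
There are absolute constants $\lambda_0,\delta_0>0$ and $d_0$ with the following property. Suppose that $|A|=|A'|$ is a sufficiently large multiple of $d_0$, and that both Cayley graphs have normalized second eigenvalue at most $\lambda_0$. Then there is a binary linear code on the squares, of rate at least $1/2$ and distance at least $\delta_0$, with the following test. The test chooses a uniform $g\in\Gamma$ and reads the squares with corner $g$. It accepts every codeword, and rejects every word with probability at least $\kappa$ times its distance from the code, where $\kappa>0$ depends only on $|A|$.
\end{theorem}

\begin{lemma}\label{lem:base}
There are an $\F_2$-vector space $\Sigma$ of bounded size, a bounded $K$, and a subspace $C\subseteq\Sigma^G$ of dimension at least $|G|$ such that:
\begin{enumerate}
\item[(i)] every nonzero $c\in C$ is nonzero on at least a $\delta_0$ fraction of $G$;
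\item[(ii)] if $w\in\Sigma^G$, and for all but a $\zeta$ fraction of $g\in G$ some codeword agrees with $w$ on $B_2gB_2$, then $\dist(w,C)\le K\zeta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a_1,\ldots,a_M\in B_2$ list, with multiplicity, the products $h_0h_1$ with $h_i\in H_i$. Let $y$ be a multiple of $d_0$ that is large in terms of $M$, and let $Z$ be a cyclic group of odd order about $y^3$. Choose $2M$ sets $Z_i,Z_i'\subseteq Z$ of size $y$ at random. With positive probability the $4M$ sets $\pm Z_i,\pm Z'_i$ are disjoint, and every nontrivial character of $Z$ has average at most $\lambda_0$ in absolute value on each of them.

In $\Gamma:=G\times Z$, let $A$ consist of the elements $(a_i,z)$ with $z\in Z_i$, and their inverses. Define $A'$ in the same way from the sets $Z_i'$. The projections of $A$ and $A'$ to $Z$ are disjoint, so $ag\ne gb$. Decompose the two adjacency operators according to the characters of $Z$. For a nontrivial character the norm is at most $\lambda_0$. For the trivial character, the norm on functions of mean zero is at most $\|P_{\{0\}}P_{\{1\}}-P_\emptyset\|\le\lambda_0$. Thus Theorem~\ref{thm:dellm} applies.

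Put $\Sigma:=\F_2^{Z\times A\times A'}$, and record at $g\in G$ the values of a codeword on all squares rooted in $\{g\}\times Z$. This defines $C$. The dimension bound and (i) are immediate.

For (ii), define a word on the squares by reading each square from $w$ at one of its four roots. Suppose that $w$ agrees with a codeword on $B_2gB_2$. Then the four copies of every square with a corner in $\{g\}\times Z$ agree, and the test accepts at all points of $\{g\}\times Z$. Hence the word is within distance $\zeta/\kappa$ of the code on the squares, and $\dist(w,C)\le\zeta+|Z||A|^2\zeta/\kappa$.
\end{proof}

\section{Repairing local views}\label{sec:repair}

A \emph{system of views of radius $r$} assigns to every vertex $v$ a function $S_v$ on $vB_r$, with values in an arbitrary set. An edge is \emph{consistent} if its two views agree on the intersection of their domains. Repeated plurality voting on a high-dimensional expander is a known tool in local testing; see for example~\cite{DDHR}. We use it to make the error negligible compared with the size of a view.

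\begin{lemma}[Repair]\label{lem:repair}
For every $r$ and $0<\theta\le1/128$, the following holds for all $r''$ that are sufficiently large in terms of $r,\theta,d,p$. If at most a $\theta$ fraction of the edges are inconsistent in a system of views of radius $r''$, then there is a function $w$ on $G$ that agrees with $S_v$ on $vB_r$ for all but a $41\theta$ fraction of the vertices $v$.
\end{lemma}
\begin{proof}
Given three distinct types, let $\eps_0$ be the sum, over their three pairs, of the probability that an edge of that pair of types is inconsistent. Let $\eps_*$ be the probability of inconsistency between the first type and a uniformly random type. By averaging, we can choose the three types so that $\eps_0+\eps_*\le4\theta$. Call them $1,2,3$. Until the last paragraph we consider only vertices of these types.

\medskip\noindent\emph{One round.}
Suppose that the views have radius $q+1$, and that the sum of the three inconsistency probabilities is $\eps\le1/32$. We construct views of radius $q$ for which this sum is at most $\eps/2$.

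For a vertex $v$, let $b(v)$ be the fraction of $g\in v$ for which the edge of the other two types at $g$ is inconsistent. For each type of $v$ we have $\Ex[b]\le\eps$, and Theorem~\ref{thm:exp} shows that the variance of $b$ is at most $\lambda^2\eps$. Hence
\begin{equation}\label{eq:heavy}
\Pr[b(v)>1/16]\le1024\lambda^2\eps.
\end{equation}

The domain of the view of every neighbor $u$ of $v$ contains $vB_q$. Color $u$ by the restriction of $S_u$ to $vB_q$. The neighbors of $v$ form a bipartite graph, whose random edge is given by a uniform $g\in v$. By Theorem~\ref{thm:exp} its second singular value is at most $\lambda$. Its edges join different colors with probability at most $b(v)$. Let $\alpha_i,\beta_i$ be the measures of color $i$ on the two sides, and put $Q:=\sum_i\alpha_i\beta_i$. Then
$$1-b(v)\le Q+\lambda\sum_i\sqrt{\alpha_i(1-\alpha_i)\beta_i(1-\beta_i)}\le Q+\lambda(1-Q),$$
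so $1-Q\le2b(v)$. Since $Q\le\max_i(\alpha_i+\beta_i)/2$, some color has measure at least $1-4b(v)$ on both sides. Let this color be the new view $S'_v$. We say that the neighbors of other colors \emph{dissent} from $v$.

Suppose that an edge $\{v,v'\}$ is inconsistent in the new system. Then every vertex completing it to a triangle dissents from $v$ or from $v'$. So at least half of these vertices dissent from the same endpoint, say $v$. If $b(v)\le1/16$, then expansion and Chebyshev's inequality show that this happens for at most a $16\lambda^2\cdot4b(v)$ fraction of the neighbors $v'$ of a given type. Summing over the six ordered pairs of types and using~\eqref{eq:heavy}, the new sum is at most $6\cdot1088\lambda^2\eps\le\eps/2$.

If $S'_v$ is not a restriction of $S_v$, then every neighbor of $v$ either dissents from $v$ or was inconsistent with $v$. Thus at most a $5\eps$ fraction of the vertices of each type change their view.

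\medskip\noindent\emph{Many rounds.}
Every $s_l$ lies in $H_1\cup H_2$. So every element of $B_{r+1}$ is a product of $L$ elements of $H_1\cup H_2$, for some bounded $L\ge r+1$. Perform $n$ rounds, where $|B_{r+1}|(L+1)2^{-n}\le\theta$, and assume that $r''\ge L+n$. At most a $10\eps_0$ fraction of the vertices of type $1$ ever change their view. Let $w(g)$ be the value at $g$ of the final view of $gH_1$.

Write $h\in B_{r+1}$ as $h_1\cdots h_L$ with $h_i\in H_1\cup H_2$, and put $g_i:=gh_1\cdots h_i$ for $0\le i\le L$. Consecutive elements $g_i$ share a vertex of type $1$ or $2$, and $gh$ lies in the domains of the views of all these vertices. If the edges $\{g_iH_1,g_iH_2\}$ are all consistent, then the final view of $gH_1$ takes the value $w(gh)$ at $gh$. For uniform $g$, each $g_i$ is uniform. By the union bound, the final view of $gH_1$ agrees with $w$ on all of $gB_{r+1}$ with probability at least $1-\theta$.

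Finally, let $v=gH_i$ be a random vertex of any type, so that $vB_r\subseteq gB_{r+1}$. Comparing the original views of $v$ and $gH_1$, we find that $S_v$ agrees with $w$ on $vB_r$ except with probability $\theta+10\eps_0+\eps_*\le41\theta$.
\end{proof}

\section{From blocks to codewords}\label{sec:global}

\subsection{Levels and blocks}
Fix a large power of two $J=2^\ell$, and set
$$\eta:=J^{-2},\qquad\theta:=10^{-4},\qquad\delta:=\eta^8/2^{13},\qquad M:=\lceil32/\eta^3\rceil.$$
Let $\pi$ be given by Theorem~\ref{thm:os} for $\delta$ and $\theta$, and put $\pi_1:=\pi\eta^2/(32M)$. These numbers depend only on $J$. Next choose
$$k_0,\ k_1,\ \ldots,\ k_J,\quad d,\quad p,\quad r_0,\ r_1,\ \ldots,\ r_J$$
in this order, each sufficiently large in terms of $J$ and of its predecessors. None of them depends on $\nu$. Let $C$ be the code of Lemma~\ref{lem:base}.

A face of size $k_t$ is said to be of \emph{level $t$}. The \emph{level $t$ window} of a vertex $v$ is $B_{r_t}vB_{r_t}$. The \emph{block} of a level $t$ face $\tau$ is the union of the level $t$ windows of its vertices. Let $C_\tau$ be the space of restrictions of codewords to this block.

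For $e\in\mathbb{Z}_p^m$ put
$$x(e):=s_1^{e_1}s_2^{e_2}\cdots s_m^{e_m}\in B_m.$$
A \emph{random translation} is $x(e)$ for a uniform $e$. Let $\sigma$ have level $j$, and let $t<j$. A \emph{random level $t$ child} of $\sigma$ is a uniform $k_t$-subset of $x\sigma$, where $x$ is a random translation. The block of a child is contained in the block of $\sigma$. A random child of a random face is a random face.

Suppose that for every face $\tau$ of level less than $J$ we are given a function
\begin{equation}\label{eq:parseval}
h_\tau:C_\tau\to\mathbb{R},\qquad\sum_{y\in C_\tau}h_\tau(y)^2\le1.
\end{equation}
We apply $h_\tau$ to words on larger sets by restricting them. For $c\in C$ and $w\in C_\sigma$ define
$$\varphi_t(c):=\Ex_{\tau\text{ of level }t}[h_\tau(c)],\qquad\Phi_t(\sigma,w):=\Ex_{\tau\text{ a level $t$ child of }\sigma}[h_\tau(w)].$$
Applying Lemma~\ref{lem:sample} to the function $\tau\mapsto\Ex_x[h_{x\tau}(c)]$ shows that for every fixed $c\in C$ and $t<j$,
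\begin{equation}\label{eq:conc}
\Ex_{\sigma\text{ of level }j}\big(\Phi_t(\sigma,c)-\varphi_t(c)\big)^2\le9k_t^2/k_j.
\end{equation}
The next theorem is a converse. A local word that is noticed at some level behaves like a global codeword at all lower levels.

\begin{theorem}[Local-to-global]\label{thm:global}
Let $j\le J$. All but a $1/J$ fraction of the faces $\sigma$ of level $j$ have the following property. For every $w\in C_\sigma$ and every $t<j$ with $|\Phi_t(\sigma,w)|\ge\eta$, there exists $c\in C$ such that
$$|\Phi_{t'}(\sigma,w)-\varphi_{t'}(c)|\le\eta\qquad\text{for all }t'<t.$$
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:global}}
The assertion is vacuous for $t=0$. Fix $1\le t<j$, and let $\cB$ be the set of faces $\sigma$ for which it fails for this $t$ and some $w$. Choose such a word $w=F_\sigma$ for every $\sigma\in\cB$. Since $J\eta=1/J$, it suffices to show that $\cB$ has measure less than $\eta$. Assume the contrary.

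A \emph{symbol} at a vertex $v$ is the restriction of a codeword to the level $t$ window of $v$. The word $F_\sigma$ induces a symbol at every vertex of every translate $x\sigma$. We first find an assignment of symbols that explains many of these words.

\begin{claim}\label{cl:dp}
There is an assignment of a symbol $S_v$ to every vertex $v$ such that the following event $\cA$ has probability at least $\pi_1$ over $\sigma$ and a random translation $x$: we have $\sigma\in\cB$, and $F_\sigma$ induces the symbol $S_v$ at all but a $4\theta$ fraction of $v\in x\sigma$.
\end{claim}
\begin{proof}
For $\tau$ of level $t$, let $L(\tau):=\{y\in C_\tau:|h_\tau(y)|\ge\eta/2\}$. By~\eqref{eq:parseval}, $|L(\tau)|\le4/\eta^2$. We identify a member of $L(\tau)$ with its tuple of symbols. For $\sigma\in\cB$, the restriction of $F_\sigma$ to a random level $t$ child $\tau$ lies in $L(\tau)$ with probability at least $\eta/2$.

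Put $k:=k_t^2$. A tuple $y$ of symbols on a face $\rho$ of size $k$ is a \emph{candidate} if $y|_\tau\in L(\tau)$ for at least an $\eta/4$ fraction of the $k_t$-subsets $\tau\subseteq\rho$. There cannot be $M$ candidates on $\rho$ at pairwise distances greater than $\theta$. Indeed, their restrictions to $\tau$ would be distinct except with probability $M^2(1-\theta)^{k_t}$, and we would get
$$8/\eta^2\le M\eta/4\le4/\eta^2+M^3(1-\theta)^{k_t},$$
which is false for large $k_t$. So there are fewer than $M$ candidates on $\rho$ such that every candidate is within distance $\theta$ of one of them.

Choose $\sigma$, $x$, and a $k$-subset $\rho\subseteq x\sigma$ at random. Let $E$ be the event that $\sigma\in\cB$ and $F_\sigma|_\rho$ is a candidate. Then $\Pr[E]\ge\eta^2/4$. Call $\rho$ \emph{active} if $\Pr[E\mid\rho]\ge\eta^2/8$. At least an $\eta^2/8$ fraction of the faces $\rho$ are active. For an active $\rho$, choose a candidate $y_\rho$ such that
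\begin{equation}\label{eq:popular}
\Pr\big[E\text{ and }\dist(F_\sigma|_\rho,y_\rho)\le\theta\ \big|\ \rho\big]\ge\eta^2/(8M).
\end{equation}
For an inactive $\rho$, let every entry of $y_\rho$ be a new letter $\perp_\rho$.

Choose $g\in G$, a set $I$ of $k_t$ types, and two independent $k$-sets of types containing $I$. Let $\tau,\rho,\rho'$ be the corresponding faces at $g$. The probability that $\rho$ is active and $y_\rho|_\tau\in L(\tau)$ is at least $\eta^3/32$. Given $g$ and $I$, the faces $\rho$ and $\rho'$ are independent and identically distributed. Hence by the Cauchy--Schwarz inequality,
$$\Pr[y_\rho|_\tau=y_{\rho'}|_\tau]\ge(\eta^3/32)^2\cdot\eta^2/4=2\delta.$$
The two sets of types meet outside $I$ with probability at most $k^2/(d+1-k)\le\delta$. So the V-test accepts with probability at least $\delta$. Let $S$ be given by Theorem~\ref{thm:os}.

Given a vertex $v$, a random face of size $k$ containing $v$ equals any specified face with probability at most $1/d$. Thus $S_v=\perp_\rho$ with probability at most $1/d$ over $\rho$ and $v\in\rho$. It follows that at most a $2/d\le\pi/2$ fraction of the faces $\rho$ are inactive and satisfy $\dist(y_\rho,S|_\rho)\le\theta$. Wherever $S_v$ is not a symbol at $v$, replace it by the zero symbol. This does not increase the distance on any active face. Now~\eqref{eq:popular} gives
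$$\Pr\big[\sigma\in\cB\text{ and }\dist(F_\sigma|_\rho,S|_\rho)\le2\theta\big]\ge\frac\pi2\cdot\frac{\eta^2}{8M}=2\pi_1.$$
If the distance on $x\sigma$ exceeds $4\theta$, then by Chebyshev's inequality the distance on $\rho$ is at most $2\theta$ with probability at most $1/(16\theta^2k)\le\pi_1$. The claim follows.
\end{proof}

Call two vertices \emph{compatible} if their symbols agree on the intersection of their windows. Any two vertices whose symbols are induced by the same $F_\sigma$ are compatible.

\begin{claim}\label{cl:compat}
All but a $9\theta$ fraction of the edges are compatible. Moreover, there are $y_1,\ldots,y_m\in B_{2m}$ such that:
\begin{enumerate}
\item[(i)] for each $l$, the vertices $v$ and $y_lv$ are compatible for all but a $9\theta$ fraction of $v$;
\item[(ii)] every $s_l$ is a word in $y_1^{\pm1},\ldots,y_m^{\pm1}$ whose length is bounded in terms of $m$ and $p$.
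\end{enumerate}
\end{claim}
\begin{proof}
On the event $\cA$, at most an $8\theta$ fraction of the edges in $x\sigma$ are incompatible. If the overall fraction exceeded $9\theta$, then Lemma~\ref{lem:sample} would give $\Pr[\cA]\le36/(\theta^2k_j)<\pi_1$.

Fix $l$. Choose $e$ uniformly, obtain $e'$ by resampling its $l$-th coordinate, and put $x=x(e)$ and $x'=x(e')$. By the Cauchy--Schwarz inequality, with probability at least $\pi_1^2$ the event $\cA$ holds for both $(\sigma,x)$ and $(\sigma,x')$. In that case $xv$ and $x'v$ are compatible for all but an $8\theta$ fraction of $v\in\sigma$.

The pairs with $e=e'$ have probability $1/p\le\pi_1^2/2$. Next fix a pair for which $xv$ and $x'v$ are incompatible for more than a $9\theta$ fraction of all vertices $v$. By Lemma~\ref{lem:sample}, the probability over $\sigma$ of the above event is then at most $9/(\theta^2k_j)<\pi_1^2/2$. So there is a pair of neither kind, and for this pair $y_l:=x'x^{-1}$ satisfies (i).

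We have $y_l=zs_l^az^{-1}$, where $a\ne0$ in $\mathbb{Z}_p$ and $z=s_1^{e_1}\cdots s_{l-1}^{e_{l-1}}$. As $p$ is prime, $s_l$ is a power of $z^{-1}y_lz$. Now (ii) follows by induction on $l$.
\end{proof}

\begin{claim}\label{cl:code}
Put $r:=r_{t-1}+2m$. There exists $c\in C$ such that $S_v$ agrees with $c$ on $B_rvB_r$ for at least $9/10$ of the vertices $v$.
\end{claim}
\begin{proof}
By Claim~\ref{cl:compat}(ii), every element of $B_r$ is a word of length at most $L$ in the $y_l^{\pm1}$, where $L$ depends only on $r,d,p$. Choose a multiple $r'$ of four that is large in terms of $r,d,p$, and put $\zeta:=2^{1-r'/2}$. We may assume that $r_t$ is large in terms of $r'$ and $L$.

Regard $S_v$ as a view of radius $r_t$ with values in $\Sigma^{B_{r_t}}$, namely $h\mapsto(S_v(uh))_{u\in B_{r_t}}$. Compatible edges are consistent. By Lemma~\ref{lem:repair}, there are functions $w_u:G\to\Sigma$ for $u\in B_{r_t}$, and a set $U$ of vertices of measure at least $1-369\theta$, such that
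\begin{equation}\label{eq:views}
w_u(h)=S_v(uh)\qquad\text{for all }v\in U,\ h\in vB_{r'},\ u\in B_{r_t}.
\end{equation}

Fix $l$. For at least half of the vertices $v$, both $v$ and $y_lv$ lie in $U$ and are compatible. For such $v$ and every $h\in vB_{r'}$, equation~\eqref{eq:views} gives
\begin{equation}\label{eq:shift}
w_{uy_l}(h)=S_v(uy_lh)=S_{y_lv}(uy_lh)=w_u(y_lh)\qquad\text{whenever }u,uy_l\in B_{r_t}.
\end{equation}
The union of these vertices has density at least $1/2$ in $G$. By Lemma~\ref{lem:cover}, the identity $w_{uy_l}(h)=w_u(y_lh)$ holds for all but a $\zeta$ fraction of $h\in G$. By substitution, so does the corresponding identity for $y_l^{-1}$.

Put $w:=w_1$, where $1$ is the identity of $G$. Write $u\in B_r$ as a word of length at most $L$. Its prefixes lie in $B_{2mL}\subseteq B_{r_t}$. Applying the identities one letter at a time shows that $w_u(h)=w(uh)$ for all but an $L\zeta$ fraction of $h$. Call $g\in G$ \emph{sound} if $w_u(h)=w(uh)$ for all $u\in B_r$ and $h\in gB_{r+1}$. All but a fraction $\zeta_1:=|B_{r+1}|^2L\zeta$ of the elements are sound.

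Suppose that $g$ is sound and that $g\in vB_{r'/2}$ for some $v\in U$. By~\eqref{eq:views}, $w$ agrees with $S_v$ on $B_rgB_{r+1}$. In particular it agrees with a codeword on $B_2gB_2$. By Lemma~\ref{lem:cover}, this covers all but a $\zeta_1+\zeta$ fraction of $g$. So Lemma~\ref{lem:base} provides $c\in C$ with $\dist(w,c)\le K(\zeta_1+\zeta)$.

Since $r'$ is large, for all but a $\theta$ fraction of $g$ the element $g$ is sound and $w=c$ on $B_rgB_{r+1}$. If in addition $v=gH_i$ lies in $U$, then $S_v=c$ on $B_rvB_r$. This holds with probability at least $1-370\theta\ge9/10$.
\end{proof}

We can now finish the proof. By Lemma~\ref{lem:sample}, except with probability $\pi_1/2$, at least half of the vertices of $x\sigma$ satisfy the conclusion of Claim~\ref{cl:code}. Combining this with Claim~\ref{cl:dp}, there is a set of faces $\sigma\in\cB$, of measure at least $\pi_1/2$, for which some translation $x$ and some $v_0\in\sigma$ satisfy
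$$F_\sigma=c\quad\text{on }B_r(xv_0)B_r.$$
For every $v\in\sigma$ and every translation $x'$ we have $x'v\subseteq B_{2m}(xv_0)B_1$. So this set contains the block of every child of $\sigma$ of level less than $t$. Thus $\Phi_{t'}(\sigma,F_\sigma)=\Phi_{t'}(\sigma,c)$ for all $t'<t$.

By~\eqref{eq:conc}, the measure of the faces $\sigma$ with $|\Phi_{t'}(\sigma,c)-\varphi_{t'}(c)|>\eta$ for some $t'<t$ is at most $9Jk_{j-1}^2/(\eta^2k_j)<\pi_1/2$. Hence for some $\sigma\in\cB$, the codeword $c$ satisfies the assertion of the theorem for $F_\sigma$. This contradicts the definition of $\cB$.\qed

\section{Proof of the main theorem}\label{sec:main}

We keep the parameters of Section~\ref{sec:global}. In the end $J$ will be chosen large in terms of $\eps$. The constants in $O(\cdot)$ are absolute.

\subsection{The code}
For a face $\tau$ of any level, let $V_\tau$ be the space of linear functionals on $C$ that depend only on the restriction to the block of $\tau$. It is the dual of $C_\tau$, and $V_\tau\subseteq V_\sigma$ whenever $\tau$ is a child of $\sigma$. Identify the levels $0,\ldots,J-1$ with $\F_2^\ell$ by binary expansion, write $\oplus$ for addition in $\F_2^\ell$, and put $\chi_u(t):=(-1)^{u\cdot t}$.

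A message is a pair $(c,u)\in C\times\F_2^\ell$. Its encoding is defined on the following \emph{points}.
\begin{itemize}
\item For $\tau$ of level $t<J$ and $a\in V_\tau$, the value at $(\tau,a)$ is $a(c)+u\cdot t$.
\item For $\sigma$ of level $J$, $a\in V_\sigma$ and $z\in\F_2^\ell$, the value at $(\sigma,a,z)$ is $a(c)+u\cdot z$.
\end{itemize}
Choose a random point by taking a uniform level in $\{0,\ldots,J\}$, a random face of that level, and uniform $a$ and $z$. The spaces $V_\tau$ have bounded dimension. So the probability of each point is an integer multiple of $1/(K'|G|)$, for a fixed integer $K'$ independent of $\nu$.

Given a large $N$, take the largest $\nu$ with $K'|G|\le N/J$. Assign to each point a number of coordinates proportional to its probability, leaving at most $N/J$ coordinates unassigned. Every codeword is zero on the unassigned coordinates. This defines $D\subseteq\F_2^N$.

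If $c\ne0$, then by Lemmas~\ref{lem:base}(i) and~\ref{lem:cover}, at every level $c$ vanishes on at most a $1/J$ fraction of the blocks. On any other block, $a(c)$ is balanced. If $c=0$ and $u\ne0$, then the encoding is exactly balanced on the assigned coordinates. Thus the encoding is injective and $D$ is $(2/J)$-balanced. Its dimension is at least $|G|$. The ratio between the orders of $G$ for consecutive $\nu$ is bounded, so the rate is at least a positive constant depending only on $J$.

To query a point, a test reads a uniformly random coordinate assigned to it, independently for each query. We may therefore replace $f$ by its averages over these sets of coordinates, which gives a $[-1,1]$-valued function on the points. Its Fourier coefficients on the blocks are
$$\widehat f_\tau(y):=\Ex_a\big[f(\tau,a)(-1)^{a(y)}\big],\qquad\widehat f_\sigma(w,u):=\Ex_{a,z}\big[f(\sigma,a,z)(-1)^{a(w)+u\cdot z}\big],$$
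for $\tau$ of level less than $J$ and $\sigma$ of level $J$. By Parseval's identity, $h_\tau:=\widehat f_\tau$ satisfies~\eqref{eq:parseval}. Define $\varphi_t$ and $\Phi_t$ accordingly, and put
$$\gamma_0:=\max_{c,u}\big|\Ex_{t<J}[\chi_u(t)\varphi_t(c)]\big|.$$
Level $J$ and the unassigned coordinates have small weight, so $|\gamma_0-\gamma|\le4/J$.

\subsection{Correlation on an initial segment}
For $\sigma$ of level $j$ and $w\in C_\sigma$, define $\Psi_{\sigma,w}:\F_2^\ell\to[-1,1]$ by $\Psi_{\sigma,w}(t):=\Phi_t(\sigma,w)$ for $t<j$, and $\Psi_{\sigma,w}(t):=0$ otherwise. Call $\sigma$ \emph{typical} if it satisfies the conclusion of Theorem~\ref{thm:global}.

\begin{lemma}\label{lem:prefix}
If $\sigma$ is typical, then for all $w\in C_\sigma$ and $u\in\F_2^\ell$,
$$|\widehat\Psi_{\sigma,w}(u)|\le\gamma_0\log(4/\gamma_0)+2/J.$$
\end{lemma}
\begin{proof}
Let $t^*$ be the largest $t<j$ with $|\Phi_t(\sigma,w)|\ge\eta$. If there is none, then $|\widehat\Psi_{\sigma,w}(u)|\le\eta$. Otherwise, Theorem~\ref{thm:global} gives $c\in C$ such that $\Psi_{\sigma,w}(t)$ is within $\eta$ of $1_{t<t^*}\varphi_t(c)$ for every $t\ne t^*$. Hence
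$$|\widehat\Psi_{\sigma,w}(u)|\le\big|\Ex_{t<J}[1_{t<t^*}\chi_u(t)\varphi_t(c)]\big|+\eta+1/J.$$
The interval $[0,t^*)$ is a disjoint union of dyadic intervals of distinct lengths $2^{-i}J$, with $i\ge1$. A dyadic interval is an affine subspace of $\F_2^\ell$, so its indicator has Fourier $\ell_1$ norm one. It therefore contributes at most $\min(\gamma_0,2^{-i})$. The sum of these bounds over $i\ge1$ is at most $\gamma_0(\log(1/\gamma_0)+2)$.
\end{proof}

\subsection{The six-query test}
The test $T_6$ proceeds as follows.
\begin{enumerate}
\item Choose $j,t_1,t_2,t_3,t_4\in\{0,\ldots,J-1\}$ uniformly, subject to $t_1\oplus t_2\oplus t_3\oplus t_4=0$ and $t_i<j$ for all $i$.
\item Choose a random face $\sigma$ of level $j$, and independent random children $\tau_i$ of levels $t_i$.
\item Choose $a_i\in V_{\tau_i}$ and $b\in V_\sigma$ uniformly. Query the four points $(\tau_i,a_i)$, and the points $(\sigma,b)$ and $(\sigma,b+a_1+a_2+a_3+a_4)$.
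\end{enumerate}
Every codeword passes. Let $P$ be the probability that all $t_i<j$, when only the condition on their sum is imposed. The $U^2$ norm is at least the mean, so for large $J$,
$$P=\Ex_{j<J}\|1_{[0,j)}\|_{U^2}^4\ge\Ex_{j<J}(j/J)^4\ge1/6.$$
We have $\Ex_b[f(\sigma,b)f(\sigma,b+a)]=\sum_w\widehat f_\sigma(w)^2(-1)^{a(w)}$. Averaging over the $a_i$, the $\tau_i$ and the $t_i$ gives
\begin{equation}\label{eq:T6}
T_6(f)=\frac1P\,\Ex_{j<J}\,\Ex_\sigma\sum_{w\in C_\sigma}\widehat f_\sigma(w)^2\sum_{u\in\F_2^\ell}\widehat\Psi_{\sigma,w}(u)^4.
\end{equation}

\paragraph{The inverse theorem}
By Parseval's identity, the inner sum in~\eqref{eq:T6} is at most $\max_u\widehat\Psi_{\sigma,w}(u)^2\le1$, and $\sum_w\widehat f_\sigma(w)^2\le1$. All but a $1/J$ fraction of the faces are typical, so Lemma~\ref{lem:prefix} gives
$$T_6(f)\le6\gamma_0^2\log^2(4/\gamma_0)+O(1/J).$$

\paragraph{The direct theorem}
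Let $(c,u)$ attain $\gamma_0$, and put
$$Y_j:=\frac1J\sum_{t<j}\chi_u(t)\varphi_t(c),\qquad\text{so that }Y_0=0\text{ and }|Y_J|=\gamma_0.$$
All terms of~\eqref{eq:T6} are nonnegative. Keep only the one given by this $u$ and the restriction of $c$. By~\eqref{eq:conc} we have $\Ex_\sigma|\widehat\Psi_{\sigma,c}(u)-Y_j|\le\eta$, and by convexity $\Ex_\sigma[\widehat f_\sigma(c)^2]\ge\varphi_j(c)^2$. Therefore
$$T_6(f)\ge\Ex_{j<J}\big[\varphi_j(c)^2Y_j^4\big]-4\eta\ge\Big(\Ex_{j<J}\big[|\varphi_j(c)|Y_j^2\big]\Big)^2-4\eta.$$
Since $|Y_{j+1}-Y_j|=|\varphi_j(c)|/J$ and all $|Y_j|\le1$, Taylor's theorem gives
$$|Y_{j+1}^3-Y_j^3|\le3Y_j^2|\varphi_j(c)|/J+3/J^2.$$
Summing over $j$ yields $\Ex_{j<J}[|\varphi_j(c)|Y_j^2]\ge\gamma_0^3/3-1/J$. Hence
$$T_6(f)\ge\gamma_0^6/9-O(1/J).$$

\subsection{Four and three queries}
Both tests choose a random face $\sigma$ of level $J$, a uniform $t<J$, a random level $t$ child $\tau$ of $\sigma$, and uniform $a\in V_\tau$, $b\in V_\sigma$ and $z\in\F_2^\ell$.

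The test $T_3$ queries $(\tau,a)$, $(\sigma,b,z)$ and $(\sigma,b+a,z\oplus t)$. Every codeword passes, and
$$T_3(f)=\Ex_\sigma\sum_{w,u}\widehat f_\sigma(w,u)^2\,\widehat\Psi_{\sigma,w}(u).$$
By Lemma~\ref{lem:prefix}, $|T_3(f)|\le\gamma_0\log(4/\gamma_0)+O(1/J)$.

The test $T_4$ also chooses an independent child $\tau'$ of level $J-1$, and a uniform $a'\in V_{\tau'}$. It queries $(\tau,a)$, $(\tau',a')$, $(\sigma,b,z)$ and $(\sigma,b+a+a',z\oplus t\oplus(J-1))$. Every codeword passes, and
$$T_4(f)=\Ex_\sigma\sum_{w,u}\widehat f_\sigma(w,u)^2\,\chi_u(J-1)\,\Phi_{J-1}(\sigma,w)\,\widehat\Psi_{\sigma,w}(u).$$
The terms with $|\Phi_{J-1}(\sigma,w)|<\eta$ contribute at most $\eta$ in absolute value. For the other terms, if $\sigma$ is typical, Theorem~\ref{thm:global} applies with $t=J-1$ and gives $|\widehat\Psi_{\sigma,w}(u)|\le\gamma_0+\eta+2/J$. Thus $|T_4(f)|\le\gamma_0+O(1/J)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
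The functions of $\gamma_0$ in the four bounds above are uniformly continuous on $[0,1]$, and $|\gamma_0-\gamma|\le4/J$. So (i), (ii) and (iii) hold, and $D$ is $\eps$-balanced, once $J$ is large in terms of $\eps$.

For the running time, the group $G$ has at most $N$ elements. The code of Theorem~\ref{thm:dellm} is defined by a local code of bounded length, which can be found by exhaustive search, as can the sets $Z_i$ and $Z'_i$. The spaces $C$ and $V_\tau$ are then computed by Gaussian elimination.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ct}]
Let $R_i$ and $N_i$ be the rate and the minimum length in Theorem~\ref{thm:main} for $\eps=1/i$. For large $n$, let $i(n)$ be the largest $i\le n$ with $R_i\ge R(n)$ and $N_i\le2^n$. Then $i(n)\to\infty$. Let $D_n$ be the code of length $2^n$ for $\eps=1/i(n)$, and use the test $T_6$.

Given $\gamma\in(0,1]$, choose $\delta\in(0,\gamma)$ with $6\delta^2\log^2(4/\delta)\le\gamma^6/40$. For large $n$, the bias is at least $\gamma^6/10$ when the correlation is at least $\gamma$, and at most $\gamma^6/20$ when the correlation is at most $\delta$. This verifies Definition~\ref{def:ct}.
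\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the direct and inverse theorems for the $U^2$ norm have analogs for codes of constant rate, with six queries in place of four. The main limitation is quantitative. Each radius $r_t$ is at least exponential in the previous one, so our bound on $1/R$ is of tower type in $1/\eps$. Also, because of the additive error, Theorem~\ref{thm:main} does not show that words within distance $\eps/2$ of the code are ever rejected.

\begin{prob}
Does Theorem~\ref{thm:main} hold with rate polynomial in $\eps$?
\end{prob}

The extra queries in $T_6$ and the logarithm in the bound for $T_3$ both come from the passage from an initial segment of the levels to all levels.

\begin{prob}
Can Corollary~\ref{cor:ct} be achieved with four queries? Can the factor $\log(4/\gamma)$ be removed from Theorem~\ref{thm:main}(iii)?
\end{prob}

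\end{document}
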